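\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\Phib}{\Phi^{\mathrm b}}
\newcommand{\bPhi}{\boldsymbol\Phi}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title[The Bethe formula in large degree]{The Bethe formula for general spin systems\\ on regular graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

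\begin{document}

\begin{abstract}
Fix a spin system with finitely many spins. We show that once $d$ is large enough, at \emph{every} temperature, random bipartite graphs have the largest free energy density among all $d$-regular graph sequences converging locally to the $d$-regular tree. Every bipartite such sequence attains this value, which is given by the two-periodic Bethe formula. No expansion or monotonicity is assumed. This answers, in large degree, a question of Dembo, Montanari, Sly and Sun. In the same range of $d$ we determine exactly when the local limit decides the free energy: it does so if and only if the symmetric and the two-periodic Bethe formulas agree. In particular the replica symmetric formula holds for every ferromagnet.
\end{abstract}

\maketitle

\section{Introduction}

Fix a set $\X$ of $q$ \emph{spins}. A \emph{specification} is a pair $(\psi,\lambda)$, where $\psi:\X^2\to[0,\infty)$ is symmetric and not identically zero, and $\lambda:\X\to(0,\infty)$. On a finite graph $G=(V,E)$ it defines weights and a \emph{partition function}
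\[
\wt(\sigma)=\prod_{uv\in E}\psi(\sigma_u,\sigma_v)\prod_{v\in V}\lambda(\sigma_v),
\qquad Z_G=\sum_{\sigma\in\X^V}\wt(\sigma).
\]
To vary the temperature, we fix a symmetric \emph{Hamiltonian} $h:\X^2\to[0,\infty)$ with $\min h=0$ and take
\begin{equation}\label{e:temp}
\psi=e^{-\beta h},\qquad 0\le\beta\le\infty,
\end{equation}
where $\beta=\infty$ means $\psi=\one\{h=0\}$. We call $\psi$ \emph{ferromagnetic} if it is a positive semidefinite matrix. The standard examples are the Potts ferromagnet, $h(a,b)=\one\{a\ne b\}$, and the Potts antiferromagnet, $h(a,b)=\one\{a=b\}$. For the latter, with $\beta=\infty$ and $\lambda\equiv1$, the partition function counts proper $q$-colorings.

Our subject is the \emph{free energy density}
\[
\phi_n=\frac1n\log Z_{G_n}
\]
of $d$-regular graphs $G_n$ on $n$ vertices which converge locally to the $d$-regular tree $\T_d$. The Bethe prediction is that $\phi_n$ converges to an explicit number $\Phi$ computed on the tree. It has been confirmed for several models with a monotone structure. Dembo and Montanari \cite{DM} treated the Ising ferromagnet. Dembo, Montanari, Sly and Sun \cite{DMSS}, building on \cite{DMS}, treated the Potts ferromagnet for even $d$, and odd $d$ was settled in \cite{BBC,CH}. The prediction is expected to hold for all ferromagnets; see for instance \cite{BDS}.

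For other models $\phi_n$ may depend on the sequence, because bipartite graphs support alternating phases that are frustrated elsewhere. On \emph{random} bipartite regular graphs, Galanis, \v Stefankovi\v c and Vigoda \cite{GSV} showed that the second moment method applies to every spin system, and the free energy density is a two-periodic version $\Phib$ of $\Phi$. For $q=2$, Sly and Sun \cite{SS} proved that all bipartite sequences converging to $\T_d$ have the limit $\Phib$, and no sequence converging to $\T_d$ does better. Whether random bipartite graphs give the maximum for general spin systems was left as an open question in \cite[\S1.3]{DMSS}.

Two obstacles appear when $q>2$.

\smallskip\noindent{\it 1.} There is in general no order on the spins that is respected by the Gibbs measure. The tree then carries many Gibbs measures, with no extremal ones to compare them to. The convergence for proper colorings in \cite{BG}, for example, needs $q>d$, where the Gibbs measure is unique.

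\smallskip\noindent{\it 2.} Local convergence gives no expansion, so different parts of $G_n$ may be in different phases. This rules out a direct use of the low temperature expansions developed for bipartite expanders \cite{JKP,GGS}. The methods that need no expansion compare $G_n$ with the complete bipartite graph $K_{d,d}$ \cite{GT,SSSZ}. For fixed $d$ they leave an error which does not vanish as $n\to\infty$.

\smallskip
In this paper we answer the question of \cite{DMSS} affirmatively for every Hamiltonian, at all temperatures, provided $d$ exceeds a threshold depending on $(h,\lambda)$. The result is an exact formula for each fixed $d$, and it holds across all phase transitions of the model. For the same $d$ we decide exactly when the Bethe prediction is valid on all locally tree-like sequences. We do not settle the question for small $d$.

The rest of this section gives the definitions and the statements. In \S\ref{s:random} we treat the two random ensembles. Weak interactions are handled in \S\ref{s:weak}, and strong interactions in \S\ref{s:strong}.

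\subsection{Local convergence}

Graphs are simple and $d$-regular, with $d\ge3$. Let $B_r(v)$ be the subgraph induced by the vertices within distance $r$ of $v$.

\begin{definition}
Let $G_n$ have $n$ vertices, where $n\to\infty$ along some set of integers. We write $G_n\to\T_d$ if, for each $r$, the number of vertices $v$ for which $B_r(v)$ is not a tree is $o(n)$.
\end{definition}

This is convergence to $\T_d$ in the sense of Benjamini and Schramm \cite{BS}. It holds whenever the girth diverges. It also holds in probability for uniformly random $d$-regular graphs and for uniformly random bipartite $d$-regular graphs \cite{Wor}.

\subsection{The Bethe prediction}

We write $H$ for Shannon entropy and $\langle f\rangle_m$ for the mean of $f$ under $m$. For a probability measure $m$ on $\X$, put
\[
F(m)=H(m)+\langle\log\lambda\rangle_m .
\]
For a probability measure $\pi$ on $\X^2$ with marginals $m,m'$, let $I(\pi)=H(m)+H(m')-H(\pi)$, and set
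\[
\bPhi(\pi)=\frac{F(m)+F(m')}2+\frac d2\Big[\langle\log\psi\rangle_\pi-I(\pi)\Big].
\]
The \emph{symmetric} and the \emph{two-periodic Bethe formulas} are
\[
\Phi=\max_{\pi\text{ symmetric}}\bPhi(\pi),\qquad \Phib=\max_\pi\bPhi(\pi).
\]
The first is the replica symmetric solution of \cite{DMSS}, in its variational form. The following facts are essentially contained in \cite{DMSS,GSV,GSVY}; we include a short proof.

\begin{proposition}\label{p:random}
Suppose $\psi>0$. The limits below are in probability.
\begin{enumerate}
\item[(a)] On random bipartite $d$-regular graphs, $\phi_n\to\Phib$.
\item[(b)] On random $d$-regular graphs, $(\phi_n-\Phi)_+\to0$. If $\Phi=\Phib$, then $\phi_n\to\Phi$.
\item[(c)] If $\psi$ is ferromagnetic, then $\Phi=\Phib$.
\end{enumerate}
\end{proposition}

\subsection{Results at all temperatures}

\begin{theorem}\label{t:max}
For every $(h,\lambda)$ there is $d_0$ such that the following holds for all $d\ge d_0$ and all $0\le\beta\le\infty$. For the model \eqref{e:temp} on any sequence $G_n\to\T_d$,
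\[
\limsup_{n\to\infty}\phi_n\le\Phib .
\]
If the graphs $G_n$ are bipartite, then $\phi_n\to\Phib$.
\end{theorem}

Thus the maximal free energy density is attained by random bipartite graphs. For example, if $d\ge d_0(q)$, then bipartite $d$-regular graphs of diverging girth have $\exp\{n\Phib+o(n)\}$ proper $q$-colorings, and no sequence $G_n\to\T_d$ has exponentially more. The same holds for the partition function of the Potts antiferromagnet at each temperature.

The second theorem identifies the models whose free energy density is a function of the local limit.

\begin{theorem}\label{t:local}
For every $(h,\lambda)$ there is $d_0$ such that, for all $d\ge d_0$ and $0\le\beta<\infty$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\phi_n$ converges for every sequence $G_n\to\T_d$;
\item[(ii)] $\phi_n\to\Phi$ for every sequence $G_n\to\T_d$;
\item[(iii)] $\Phi=\Phib$.
\end{enumerate}
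All three hold if $\psi$ is ferromagnetic.
\end{theorem}

So, in large degree, the formula proved in \cite{DMSS} for the Potts model is valid for all ferromagnets, and it fails on some graph sequence only if it already fails on random bipartite graphs.

\subsection{Results in two overlapping regimes}

We deduce Theorems~\ref{t:max} and~\ref{t:local} from two results with overlapping ranges. For the first, let $\xi=\log\psi$ and define
\begin{equation}\label{e:j}
j(m,m')=\max\big\{\langle\xi\rangle_\pi-I(\pi):\ \pi\text{ has marginals }m,m'\big\}.
\end{equation}
For an array $\underline m=(m_v)_{v\in V}$ of probability measures on $\X$, the \emph{Bethe functional of $G$} is
\[
\B_G(\underline m)=\sum_{v\in V}F(m_v)+\sum_{uv\in E}j(m_u,m_v).
\]

\begin{theorem}\label{t:weak}
There is $\kappa_q>0$, depending only on $q$, such that the following holds for all $d\ge3$ and all $\lambda$. If $\max|\xi|\le\kappa_q/\sqrt d$ and $G_n\to\T_d$, then
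\[
\log Z_{G_n}=\max_{\underline m}\B_{G_n}(\underline m)+o(n).
\]
\end{theorem}

Uniqueness on the tree is typically lost at $\beta$ of order $1/d$, so for large $d$ this range reaches far into the ordered phases. The closest earlier result is that of Montanari and Ren \cite{MR}, who show that local convergence determines the free energy of Ising models under a spectral condition on the couplings.

\begin{theorem}\label{t:strong}
For every $\lambda$ there is $d_0$ such that the following holds for $d\ge d_0$. Suppose that $\max\psi=1$ and that no entry of $\psi$ lies in $(1-d^{-2/3},1)$. Let $G_n\to\T_d$.
\begin{enumerate}
\item[(a)] We have $\limsup_n\phi_n\le\Phib$.
\item[(b)] If the $G_n$ are bipartite, then $\phi_n\to\Phib$.
\item[(c)] If $\psi>0$ and $\Phi=\Phib$, then $\phi_n\to\Phi$.
\end{enumerate}
\end{theorem}

After rescaling, Theorem~\ref{t:strong} applies to any fixed specification once $d$ is large, including those with hard constraints.

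\begin{proof}[Proof of Theorems~\ref{t:max} and~\ref{t:local}]
We check that (a)--(c) of Theorem~\ref{t:strong} hold for all $\beta$. If $\beta\max h>\kappa_q/\sqrt d$, then for large $d$ every entry of $e^{-\beta h}$ other than $1$ is at most $1-d^{-2/3}$, and Theorem~\ref{t:strong} applies. Otherwise Theorem~\ref{t:weak} applies. By regularity,
\[
\B_G(\underline m)=\sum_{uv\in E}\Big[\frac{F(m_u)+F(m_v)}d+j(m_u,m_v)\Big]\le n\Phib .
\]
On a bipartite graph, equality is attained by an array that is constant on each side. On any graph, the best constant array gives at least $n\Phi$. This yields (a)--(c), and hence Theorem~\ref{t:max} and the implication (iii)$\Rightarrow$(ii).

Clearly (ii) implies (i). If $\Phi<\Phib$, we alternate between typical graphs from the two ensembles of Proposition~\ref{p:random} and obtain a sequence violating (i). The last assertion is Proposition~\ref{p:random}(c).
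\end{proof}

Both regimes use the same substitute for expansion. All but $o(n)$ eigenvalues of $G_n$ lie in $[-2\sqrt d,2\sqrt d]$. After conditioning on $o(n)$ bits that record the spins along the other eigenvectors, $G_n$ acts on the remaining fluctuations like a near-Ramanujan graph. Conditioning on a few outlying directions is familiar from mean-field approximation and sampling \cite{BM,KLR}, and a related principle appears in sofic entropy theory \cite{Hay}.

For weak interactions we reveal the spins one at a time, in the spirit of the pinning arguments of \cite{Mon,JKR}, and compare the entropy spent with the decrease of $\B_G$. The tree structure controls the effect near the revealed vertex, and the spectral bound controls the effect far from it. For strong interactions, the same conditioning splits the graph into an ordered region and a remainder. The ordered region is evaluated exactly by a polymer expansion like those of \cite{JKP,GGS}. The remainder is estimated crudely, but the error is proportional to its size and is outweighed by its energy cost.

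\section{Random regular graphs}\label{s:random}

\begin{proof}[Proof of Proposition~\ref{p:random}]
We work with the configuration model and its bipartite version. In both, $\log Z$ deviates from its mean by $\delta n$ with probability at most $e^{-c(\delta)n}$, and the graph is simple with probability bounded away from zero \cite{Wor}. So it suffices to prove (a) and (b) in these models.

In the first model, $\E Z=e^{n\Phi+o(n)}$ by \cite[Theorem~1]{DMSS}, and Markov's inequality gives the first part of (b). In the bipartite model, Stirling's formula shows that the expected number of configurations with empirical edge law $\pi$ is
\[
\exp\Big\{\frac n2\big[H(m)+H(m')\big]-\frac{dn}2I(\pi)+O(\log n)\Big\}.
\]
Hence $\E Z=e^{n\Phib+o(n)}$ there.

Next, $Z^2$ is the partition function of $(\psi\otimes\psi,\lambda\otimes\lambda)$. Let $((X_1,X_2),(Y_1,Y_2))$ have law $\pi$. Use the chain rule for $H(\pi)$, the bound $H(X_1,X_2)\ge H(X_1)+H(X_2\mid X_1,Y_1)$, and the same bound for $Y$. They show that the functional of the product specification at $\pi$ is at most
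\[
\bPhi\big(\text{law of }(X_1,Y_1)\big)+\E\,\bPhi\big(\text{law of }(X_2,Y_2)\text{ given }(X_1,Y_1)\big)\le2\Phib .
\]
Thus $\E Z^2\le e^{2n\Phib+o(n)}$ in both models. Whenever $\E Z=e^{n\Phib+o(n)}$, the Paley--Zygmund inequality gives $\Prob(Z\ge\frac12\E Z)\ge e^{-o(n)}$. Concentration then gives $\phi_n\to\Phib$, which proves (a) and (b).

For (c), put $p=d/(d-1)$ and $\tilde\psi(a,b)=\psi(a,b)[\lambda(a)\lambda(b)]^{1/d}$. Then
\[
\tfrac2d\,\bPhi(\pi)=H(\pi)+\langle\log\tilde\psi\rangle_\pi-\frac{H(m)+H(m')}p,
\qquad
-\frac{H(m)}p=\max_{f\ge0,\ \|f\|_p=1}\langle\log f\rangle_m .
\]
Maximizing over $\pi$ first shows that $\frac2d\Phib$ is the maximum of $\log(f^{\mathsf T}\tilde\psi g)$ over nonnegative $f,g$ with $\|f\|_p=\|g\|_p=1$. If $\psi$ is positive semidefinite, then by Cauchy--Schwarz we may take $f=g$. The corresponding maximizer $\pi(a,b)\propto f(a)\tilde\psi(a,b)f(b)$ is symmetric.
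\end{proof}

\section{Weak interactions}\label{s:weak}

In this section we prove Theorem~\ref{t:weak}. Let $\A$ be the adjacency matrix of $G=G_n$, and write $|\cdot|$ for the Euclidean norm. Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors of $\A$ with eigenvalue outside $[-2\sqrt d,2\sqrt d]$. The first lemma is used again in \S\ref{s:strong}.

\begin{lemma}\label{l:out}
We have $\tr\Pi=o(n)$. For every map $f:\X^V\to[0,1]^V$ there is a partition of $\X^V$ into $e^{o(n)}$ classes, on each of which $\Pi f$ varies by $o(\sqrt n)$. These error terms do not depend on $f$.
\end{lemma}

\begin{proof}
The moments of the empirical spectral distribution of $\A$ converge to those of the Kesten--McKay law, which is supported on $[-2\sqrt{d-1},2\sqrt{d-1}]$ \cite{McK}. Hence $\tr\Pi=o(n)$. Put $\delta=(1+\tr\Pi)/n$. The ball of radius $\sqrt n$ in the range of $\Pi$ has a $\delta\sqrt n$-net with at most $(3/\delta)^{\tr\Pi}=e^{o(n)}$ points. Classify $\sigma$ by the net point closest to $\Pi f(\sigma)$.
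\end{proof}

\subsection{The edge term}

Put $\kappa=\max|\xi|$. In this section $C$ denotes constants depending only on $q$, and $C'$ denotes constants that may also depend on $d$.

\begin{lemma}\label{l:j}
If $\kappa$ is small enough in terms of $q$, then:
\begin{enumerate}
\item[(a)] $H(m')+j(m,m')$ is jointly concave in $(m,m')$;
\item[(b)] $j(m,m')-m^{\mathsf T}\xi m'$ is smooth on the product of the closed simplices, with Hessian of norm at most $C\kappa^2$;
\item[(c)] the maximizer in \eqref{e:j} has the form $\pi(a,b)=m(a)P(a,b)$, where the stochastic matrix $P$ satisfies $\|fP\|_1\le C\kappa\|f\|_1$ for all $f$ with $\sum_af(a)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function in (a) is the maximum of $H(Y\mid X)+\E\,\xi(X,Y)$ over pairs $(X,Y)$ with marginals $m,m'$. It is concave because conditional entropy is concave in the joint law.

For the other parts, consider the following equations for $\alpha,\alpha'\in\R^\X$, taken modulo constant functions:
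\[
\alpha(a)=-\log\sum_bm'(b)e^{\xi(a,b)+\alpha'(b)},\qquad
\alpha'(b)=-\log\sum_am(a)e^{\xi(a,b)+\alpha(a)} .
\]
At $\xi=0$ the right-hand sides vanish identically modulo constants. By the implicit function theorem and compactness, for small $\kappa$ there is a solution of size $O(\kappa)$ that is smooth in $(m,m',\xi)$, up to the boundary of the simplices. The probability measure
\[
\pi(a,b)=z^{-1}m(a)m'(b)e^{\xi(a,b)+\alpha(a)+\alpha'(b)}
\]
has marginals $m,m'$. Any other $\pi'$ with these marginals satisfies
\[
\langle\xi\rangle_{\pi'}-I(\pi')=\log z-\langle\alpha\rangle_m-\langle\alpha'\rangle_{m'}-D(\pi'\|\pi),
\]
where $D(\cdot\|\cdot)$ is relative entropy. So $\pi$ is the maximizer, $j$ is smooth in $(m,m',\xi)$, and $\nabla_\xi j=\pi$. At $\xi=0$ we have $j=0$ and $\pi=m\otimes m'$. Thus $j-m^{\mathsf T}\xi m'$ vanishes to second order in $\xi$ for every $(m,m')$, which gives (b). Finally $P(a,b)=m'(b)(1+O(\kappa))$, which gives (c).
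\end{proof}

\subsection{Pinning}

Fix an ordering $z_1,\dots,z_n$ of $V$. A \emph{pinning sequence} is a martingale $\underline m^0,\dots,\underline m^n$ of arrays, with $\underline m^0$ deterministic, built as follows. At step $k$ a spin $\sigma_{z_k}$ is drawn from $m^{k-1}_{z_k}$. The array $\underline m^k$ is a function of $\sigma_{z_1},\dots,\sigma_{z_k}$, and $m^k_{z_k}$ is the point mass at $\sigma_{z_k}$. By the martingale property a point mass never changes, so $\B_G(\underline m^n)=\log\wt(\sigma)$.

Consider one step, from $\underline m=\underline m^{k-1}$ to $\underline m'=\underline m^k$, and write $z=z_k$. With $\E_k$ the expectation given the first $k-1$ spins, set
\[
f_v=m'_v-m_v,\qquad i_v=H(m_v)-\E_kH(m'_v),\qquad
\Delta_{uv}=\E_k\,j(m'_u,m'_v)-j(m_u,m_v),
\]
and
\[
D_k=\sum_{e\in E}\Delta_e-\sum_{v\ne z}i_v .
\]
Then $\B_G(\underline m)-\E_k\B_G(\underline m')=H(m_z)-D_k$. Summing over $k$ and using the chain rule for entropy gives
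\begin{equation}\label{e:pin}
H(\sigma)+\E\log\wt(\sigma)=\B_G(\underline m^0)+\sum_{k=1}^n\E D_k .
\end{equation}
Since $\E_kf_v=0$, Pinsker's inequality and Lemma~\ref{l:j}(b) give
\begin{equation}\label{e:taylor}
i_v\ge\tfrac12\E_k|f_v|^2,\qquad
\big|\Delta_{uv}-\E_kf_u^{\mathsf T}\xi f_v\big|\le C\kappa^2\,\E_k\big(|f_u|^2+|f_v|^2\big).
\end{equation}
In particular $|\Delta_{uv}|\le C\,\E_k(|f_u|^2+|f_v|^2)$.

\begin{proof}[Proof of Theorem~\ref{t:weak}]
Fix an integer $R\ge1$. Call $z$ \emph{regular} if $B_R(z)$ is a tree; all but $o(n)$ vertices are regular.

\smallskip\noindent{\it Upper bound.}
Apply Lemma~\ref{l:out} to the $q$ vectors $(\one\{\sigma_v=a\})_{v\in V}$ and take the common refinement. Let $\Omega$ be a class of largest total weight, and draw $\sigma\in\Omega$ with probability proportional to $\wt(\sigma)$. The left side of \eqref{e:pin} is then the logarithm of the weight of $\Omega$, which is at least $\log Z_G-o(n)$. The conditional marginals of $\sigma$ given $\sigma_{z_1},\dots,\sigma_{z_k}$ form a pinning sequence. Write $f^k=(f_v)_{v\in V}$ for its $k$-th increment, and let $\Pi$ act on each of the $q$ coordinates. Martingale increments are orthogonal, so
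\begin{equation}\label{e:orth}
\sum_k\E|f^k|^2\le n,\qquad \sum_k\E|\Pi f^k|^2=o(n).
\end{equation}

Consider step $k$. Let $s_r$ be the sum of $\E_k|f_v|^2$ over the vertices at distance $r$ from $z$. If $z$ is regular, choose $r\in\{1,\dots,R\}$ with $s_r+s_{r+1}\le(2/R)\E_k|f^k|^2$. Otherwise take $r=0$, so that $s_r+s_{r+1}\le C'$. We split the edges into three groups.

The edges of the tree $B_r(z)$ correspond bijectively to its vertices other than $z$, each edge $uv$ being assigned to its endpoint $v$ farther from $z$. By Lemma~\ref{l:j}(a), $\Delta_{uv}\le i_v$. So these edges contribute at most the sum of $i_v$ over $v\in B_r(z)\setminus\{z\}$.

The edges with exactly one endpoint in $B_r(z)$ contribute at most $C'(s_r+s_{r+1})$.

For the remaining edges, let $g$ be the vector $f^k$ with its entries in $B_r(z)$ set to zero. The operator norm of $\xi$ is at most $q\kappa$. So by \eqref{e:taylor} these edges contribute at most
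\[
\tfrac12\E_k\langle g,(\A\otimes\xi)g\rangle+Cd\kappa^2\,\E_k|g|^2
\le\big(q\kappa\sqrt d+Cd\kappa^2\big)\E_k|g|^2+C'\,\E_k|\Pi g|^2 .
\]
If $\kappa_q$ is small, the coefficient in parentheses is at most $\frac12$. The first term on the right is then at most the sum of $i_v$ over $v\notin B_r(z)$.

Altogether,
\[
D_k\le C'(s_r+s_{r+1})+C'\,\E_k|\Pi g|^2 .
\]
To bound the last term, note that $|f_v|^2\le2$, so that by Cauchy--Schwarz
\[
|\Pi g|^2\le2|\Pi f^k|^2+2|\Pi(f^k-g)|^2\le2|\Pi f^k|^2+4d^{R+1}\sum_{v\in B_R(z)}\Pi_{vv}.
\]
Summed over $z$, the final term is at most $4d^{2R+2}\tr\Pi=o(n)$. With \eqref{e:orth} we obtain $\sum_k\E D_k\le C'n/R+o(n)$. By \eqref{e:pin},
\[
\log Z_G\le\max\B_G+C'n/R+o(n).
\]

\smallskip\noindent{\it Lower bound.}
Let $\underline m^0$ maximize $\B_G$. We construct a pinning sequence from it. If $z$ is not regular, pin $z$ and leave the other entries unchanged; then $D_k\ge-C'$.

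If $z$ is regular, consider the Markov chain on the tree $B_R(z)$ whose law on each edge $uv$ is the maximizer in \eqref{e:j} for $(m_u,m_v)$. For $v\in B_R(z)$, let $m'_v$ be the marginal of this chain given the spin at $z$. Put $m'_v=m_v$ elsewhere. This is a martingale step.

Let $uv$ be an edge of the tree, with $v$ farther from $z$. The conditioning does not change the transition matrix from $u$ to $v$. So the conditional law of the edge is a coupling of $m'_u$ and $m'_v$ for which $H(Y\mid X)+\E\,\xi(X,Y)$ has mean $H(m_v)+j(m_u,m_v)$. Hence $\Delta_{uv}\ge i_v$.

By Lemma~\ref{l:j}(c), $\|f_u\|_1\le2(C\kappa)^R$ at distance $R$ from $z$. At most $d^{R+1}$ edges leave the ball, so $D_k\ge-C'(C^2\kappa^2d)^R\ge-C'2^{-R}$ if $\kappa_q$ is small. The left side of \eqref{e:pin} is at most $\log Z_G$ by the Gibbs variational principle. Therefore
\[
\log Z_G\ge\max\B_G-C'2^{-R}n-o(n).
\]
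Letting $R\to\infty$ in both bounds completes the proof.
\end{proof}

\section{Strong interactions}\label{s:strong}

In this section we prove Theorem~\ref{t:strong}. Throughout,
\[
t=d^{-2/3},\qquad K=d^{1/20},\qquad\eta=K^{-2}.
\]
The constants $c,C>0$ depend only on $(q,\lambda)$, and $d$ is large in terms of $(q,\lambda)$. Terms $o(n)$ are taken as $n\to\infty$ with everything else fixed.

Call $(a,b)$ a \emph{conflict} if $\psi(a,b)<1$, in which case $\psi(a,b)\le1-t$. For $L\subseteq\X$, let $\lambda(L)=\sum_{a\in L}\lambda(a)$, and let $\lambda_L$ be the probability measure on $L$ proportional to $\lambda$. Let $L^*$ be the set of spins that conflict with no element of $L$. Define
\[
\Lambda=\max_L\lambda(L)\lambda(L^*),\qquad\D=\{L:\lambda(L)\lambda(L^*)=\Lambda\}.
\]
If $L\in\D$, then $L^*\in\D$ and $L^{**}=L$, by maximality. In \S\ref{ss:poly} we define small corrections $\zeta(L)$ for $L\in\D$. They satisfy $|\zeta(L)|\le e^{-K/2}$ and depend continuously on $\psi$ while the set of conflicts is fixed. Put
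\[
\Phi_L=\tfrac12\big[\log\Lambda+\zeta(L)+\zeta(L^*)\big],\qquad\Phi_*=\max_{L\in\D}\Phi_L .
\]

\begin{proposition}\label{p:lower}
Let $G_n\to\T_d$ and $L\in\D$. If the $G_n$ are bipartite, or if $L=L^*$, then $\liminf_n\phi_n\ge\Phi_L$.
\end{proposition}

\begin{proposition}\label{p:upper}
If $\psi>0$ and $G_n\to\T_d$, then $\limsup_n\phi_n\le\Phi_*$. Suppose that equality holds, and that $\Phi_L<\Phi_*$ whenever $L=L^*$. Then, for each $\delta>0$, infinitely many $G_n$ have a cut containing all but $\delta n$ edges.
\end{proposition}

We derive the theorem from these two propositions before proving them.

\begin{proof}[Proof of Theorem~\ref{t:strong}]
Suppose first that $\psi>0$. By the two propositions, $\phi_n\to\Phi_*$ along every bipartite sequence. Proposition~\ref{p:random}(a) then identifies $\Phi_*=\Phib$, and (a) and (b) follow.

For general $\psi$, replace it by $\max(\psi,\delta)$ with $\delta>0$ small. This increases $Z_G$ and does not change the conflicts. As $\delta\downarrow0$, the values of $\Phi_*$ and $\Phib$ converge to those of $\psi$; for $\Phib$ this is because it is a maximum over a compact set of continuous functions that decrease as $\delta\downarrow0$. This gives $\Phi_*=\Phib$ and (a). Part (b) then follows from Proposition~\ref{p:lower}.

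For (c), Proposition~\ref{p:random}(b) shows that $\phi_n\to\Phi_*$ on random $d$-regular graphs. For large $d$, with high probability no cut in such a graph contains three quarters of the edges (by a first moment bound, or see \cite{DMSen}). So by Proposition~\ref{p:upper} some $L=L^*$ has $\Phi_L=\Phi_*$. Proposition~\ref{p:lower} now gives the matching lower bound on every sequence.
\end{proof}

\subsection{The polymer expansion}\label{ss:poly}

A \emph{frame} on $G$ consists of a set $W\subseteq V$, lists $L_v\in\D$ for $v\in W$, and a set of edges within $W$ called \emph{internal}. We require that $L_u=L_v^*$ for each internal edge $uv$, and that each vertex of $W$ meets at least $d/3$ internal edges. Let $W_\partial$ be the set of vertices of $W$ that meet an edge which is not internal.

A vertex $u\in W$ is a \emph{defect} of a configuration if $\sigma_u\notin L_u$. Given the set $D$ of defects and their spins $\sigma_D$, put
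\[
z_x=\sum_{a\in L_x}\lambda_{L_x}(a)\prod_{u\in D:\ ux\text{ internal}}\psi(a,\sigma_u),\qquad x\in W\setminus D .
\]
Define
\begin{equation}\label{e:w}
w(D)=\sum_{\sigma_D}\ \prod_{u\in D}\frac{2^{\one\{u\in W_\partial\}}\lambda(\sigma_u)}{\lambda(L_u)}
\prod_{\substack{uu'\text{ internal}\\ u,u'\in D}}\psi(\sigma_u,\sigma_{u'})
\prod_{x\in W\setminus D}z_x^{\,1-\frac12\one\{x\in W_\partial\}},
\end{equation}
where the sum is over spins $\sigma_u\notin L_u$. The modifications on $W_\partial$ will absorb errors in \S\ref{ss:upper}.

Say that two vertices are \emph{linked} if a path of at most two internal edges joins them. Then $w(D)$ is the product of $w(\gamma)$ over the linked components $\gamma$ of $D$. Call a set $S\subseteq V$ \emph{sparse} if
\[
|\A\one_S|^2\le2\eta d^2|S| .
\]
A \emph{polymer} is a nonempty sparse subset of $W$ that is connected under linking. Every single vertex of $W$ is a polymer. Two polymers are \emph{compatible} if their union is not connected under linking. Let $\Xi$ be the sum of $\prod_\gamma w(\gamma)$ over all families of pairwise compatible polymers.

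\begin{lemma}\label{l:poly}
There are numbers $\zeta(L)$, with the properties stated before Proposition~\ref{p:lower}, such that uniformly over frames on $G_n\to\T_d$,
\[
\Big|\log\Xi-\sum_{v\in W}\zeta(L_v)\Big|\le e^{-K/4}|W_\partial|+o(n).
\]
\end{lemma}

\begin{proof}
We first bound the weight of a polymer $\gamma$. For $x\in W$, let $k_x$ be the number of internal edges from $x$ to $\gamma$. If $ux$ is such an edge, then $\sigma_u\notin L_x^*$, so $\sigma_u$ conflicts with some spin of $L_x$. One spin of $L_x$ therefore has at least $k_x/q$ conflicts. For $x\notin\gamma$ this gives
\[
z_x\le1-c\big[1-(1-t)^{k_x/q}\big]\le\exp\Big\{-c\,\frac{tk_x}{1+tk_x}\Big\}.
\]
We have $d|\gamma|/3\le\sum_xk_x\le d|\gamma|$, and $\sum_xk_x^2\le2\eta d^2|\gamma|$ by sparsity. Since $\eta td\ge1$, Cauchy--Schwarz gives
\[
\sum_{x\in W}\frac{tk_x}{1+tk_x}\ge\frac{t\,(\sum_xk_x)^2}{\sum_xk_x+t\sum_xk_x^2}
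\ge\frac{td\,|\gamma|}{9(1+2\eta td)}\ge\frac{K^2|\gamma|}{27}.
\]
The vertices of $\gamma$ contribute at most $|\gamma|$ to the left side. Hence
\[
w(\gamma)\le C^{|\gamma|}e^{-cK^2|\gamma|}\le e^{-K|\gamma|}.
\]
Each vertex lies in at most $(ed^2)^k$ polymers of size $k$. So for every polymer $\gamma$,
\[
\sum_{\gamma'\text{ incompatible with }\gamma}w(\gamma')\,e^{|\gamma'|+K|\gamma'|/2}\le|\gamma| .
\]

This is the hypothesis of the Koteck\'y--Preiss theorem \cite{KP}, whose conclusion is as follows. We have $\log\Xi=\sum_\Gamma\varphi(\Gamma)$, where $\Gamma$ ranges over \emph{clusters}, that is, sets of polymers connected under incompatibility. The term $\varphi(\Gamma)$ is a continuous function of the weights of the polymers in $\Gamma$ alone. Moreover, for each polymer $\gamma$, the sum of $|\varphi(\Gamma)|\exp\{\frac K2\sum_{\gamma'\in\Gamma}|\gamma'|\}$ over the clusters containing a polymer incompatible with $\gamma$ is at most $|\gamma|$.

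Write $\bar\Gamma$ for the union of the polymers in $\Gamma$. Taking $\gamma=\{v\}$ gives
\begin{equation}\label{e:kp}
\sum_{\Gamma:\ v\in\bar\Gamma}|\varphi(\Gamma)|\,e^{K|\bar\Gamma|/2}\le1 .
\end{equation}
We have $\log\Xi=\sum_{v\in W}\zeta_v$, where $\zeta_v=\sum_{\Gamma:\,v\in\bar\Gamma}\varphi(\Gamma)/|\bar\Gamma|$.

Define $\zeta(L)$ by the same series at the root of $\T_d$, for the frame in which all edges are internal and the lists alternate between $L$, at the root, and $L^*$. The bound \eqref{e:kp} holds for each finite set of polymers on $\T_d$. So this series converges uniformly in $\psi$, and $|\zeta(L)|\le e^{-K/2}$.

For $v\in W$, let $k$ be the largest integer such that $B_{2k}(v)$ is a tree disjoint from $W_\partial$, with $k=0$ if there is none. The terms with $|\bar\Gamma|\le k$ are the same in $\zeta_v$ and in $\zeta(L_v)$. Hence $|\zeta_v-\zeta(L_v)|\le2e^{-K(k+1)/2}$. For each $k$, at most $d^{2k+3}|W_\partial|+o(n)$ vertices have this value of $k$. Summing over $k$, with dominated convergence for the $o(n)$ terms, proves the lemma.
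\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Take $W=V$, with all edges internal, and give the two sides the lists $L$ and $L^*$. If $L=L^*$, give every vertex the list $L$. Then $W_\partial$ is empty, and the total weight of the configurations with defect set $D$ is $\Lambda^{n/2}w(D)$. Therefore $Z_G\ge\Lambda^{n/2}\,\Xi$, and Lemma~\ref{l:poly} applies.
\end{proof}

\subsection{The upper bound}\label{ss:upper}

For probability measures $m,m'$ on $\X$, let $\chi(m,m')$ be the probability of a conflict under $m\otimes m'$. Put
\[
\rho(m,m')=\min_{L\in\D}\big(\|m-\lambda_L\|_1+\|m'-\lambda_{L^*}\|_1\big).
\]

\begin{lemma}\label{l:mf}
For all $m,m'$,
\[
F(m)+F(m')-\tfrac12K\chi(m,m')\le\log\Lambda+Ce^{-cK}-c\,\rho(m,m')^2 .
\]
\end{lemma}

\begin{proof}
Let $\rho_0$ be half the smallest positive entry of the measures $\lambda_L$, $L\in\D$. If $\chi=0$, then $F(m)+F(m')\le\log\Lambda$, with equality only if $\rho=0$. By compactness there is $c_1>0$ such that $F(m)+F(m')\le\log\Lambda-c_1$ whenever $\rho\ge\rho_0$ and $\chi\le c_1$. If $\chi>c_1$, the left side of the claim is at most $\log\Lambda-c_1$ because $K$ is large. This settles the case $\rho\ge\rho_0$.

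Now let $\rho<\rho_0$, with the minimum attained at $L$. Each spin outside $L$ conflicts with a spin of $L^*$, and each spin outside $L^*$ conflicts with a spin of $L$. So
\[
\chi(m,m')\ge\rho_0\big[m(\X\setminus L)+m'(\X\setminus L^*)\big].
\]
Let $\tilde\lambda$ be the probability measure proportional to $\lambda(a)\exp\{-\frac12K\rho_0\one\{a\notin L\}\}$. It is within $Ce^{-cK}$ of $\lambda_L$, and
\[
F(m)-\tfrac12K\rho_0\,m(\X\setminus L)\le\log\lambda(L)+Ce^{-cK}-D(m\|\tilde\lambda).
\]
Add the same bound for $m'$ and apply Pinsker's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
Fix $\eps>0$.

\smallskip\noindent{\it Step 1. Conditioning.}
For nonempty $\Omega\subseteq\X^V$, let $Z(\Omega)$ be its total weight. Let $m^\Omega_v$ be the marginals of the probability measure on $\Omega$ proportional to $\wt$. Choose $\Omega$ to maximize
\[
\log Z(\Omega)+\eps\sum_v|m_v^\Omega|^2 ,
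\]
draw $\sigma$ from the corresponding measure, and write $m_v=m_v^\Omega$. Comparison with $\X^V$ gives
\begin{equation}\label{e:value}
H(\sigma)+\E\log\wt(\sigma)=\log Z(\Omega)\ge\log Z_G-\eps n .
\end{equation}

Let $Y$ be a function of $\sigma$, and let $m_v^Y$ be the conditional marginals given $Y$. Compare $\Omega$ with each level set of $Y$ in $\Omega$, and average. This gives $\sum_v\E|m_v^Y-m_v|^2\le H(Y)/\eps$.

Given a map $f:\X^V\to[0,1]^V$, take $Y$ to be the class of $\sigma$ in the partition of Lemma~\ref{l:out}. Then $H(Y)=o(n)$, and with $\bar f=\E[f\mid Y]$ we obtain
\begin{equation}\label{e:temper}
\sum_v\E\|m_v^Y-m_v\|_1=o(n),\qquad
\E|\A(f-\bar f)|^2\le4d\,\E|f|^2+o(n).
\end{equation}

\smallskip\noindent{\it Step 2. The frame.}
Give $v$ the list $L_v=L$ if $L\in\D$ and $\|m_v-\lambda_L\|_1\le\eta$. There is at most one such $L$. Call an edge $uv$ \emph{good} if both endpoints have lists and $L_u=L_v^*$, and call it \emph{bad} otherwise. Let $N$ be the number of bad edges.

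Let $U_0$ be the set of vertices that meet at least $d/K^2$ bad edges. It contains every vertex without a list, and $|U_0|\le2K^2N/d$. Enlarge $U_0$ by repeatedly adding any vertex with at least $3d/5$ neighbors in the current set, and call the result $U$. Each addition lowers the edge boundary by at least $d/5$, so $|U|\le6|U_0|$.

Put $W=V\setminus U$, and declare the good edges within $W$ to be internal. Each $v\in W$ has more than $2d/5$ neighbors in $W$ and meets fewer than $d/K^2$ bad edges, so this is a frame. Let $N'$ be the number of edges that are not internal. Then
\begin{equation}\label{e:sizes}
|U|\le12K^2N/d,\qquad N'\le13K^2N,\qquad|W_\partial|\le2N' .
\end{equation}

Set $\tilde m_v=\lambda_{L_v}$ for $v\in W$, and $\tilde m_v=m_v$ for $v\in U$. On a bad edge, either an endpoint has no list or the lists do not match. In both cases
\begin{equation}\label{e:bad}
\rho(\tilde m_u,\tilde m_v)\ge\eta .
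\end{equation}

\smallskip\noindent{\it Step 3. Defects are sparse.}
Starting from the defect set of $\sigma$, remove non-sparse subsets one at a time until all remaining subsets are sparse. Let $S=S(\sigma)$ be the union of the removed sets. Since $\A$ has nonnegative entries, $|\A\one_S|^2\ge2\eta d^2|S|$.

Apply \eqref{e:temper} with $f=\one_S$. Here $\bar f$ vanishes on $U$. For $v\in W$,
\[
\bar f_v\le m_v^Y(\X\setminus L_v)\le\eta+\|m_v^Y-m_v\|_1 .
\]
So $\E|\bar f|^2\le\eta\,\E|S|+o(n)$, and
\[
2\eta d^2\,\E|S|\le\E|\A\bar f|^2+\E|\A(f-\bar f)|^2\le(\eta d^2+4d)\,\E|S|+o(n).
\]
Since $\eta d>4$, it follows that $\E|S|=o(n)$.

Let $\tau$ be obtained from $\sigma$ by resetting each spin in $S$ to a fixed element of its list. Then $\tau_U=\sigma_U$, and every set of defects of $\tau$ is sparse. Also $H(\sigma)\le H(\tau)+o(n)$. Since $\psi>0$, we have $\E\log\wt(\sigma)\le\E\log\wt(\tau)+o(n)$.

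\smallskip\noindent{\it Step 4. Softening the edges that are not internal.}
As $K/d\le t$, on these edges we may bound $\psi$ above by $\exp\{-(K/d)\one\{\text{conflict}\}\}$. Let $M$ be the set of bad edges within $W$. For $v\in W$ and $a\in L_v$, put
\[
y_v(a)=\frac Kd\,\#\{u\in U:\ uv\in E,\ (a,\sigma_u)\text{ is a conflict}\},
\qquad\theta_v(a)=\min\{y_v(a),4/K\},
\]
and put $\theta_v(a)=0$ for $a\notin L_v$. Define
\[
Z_W=\sum_{\tau_W}\ \prod_{v\in W}\lambda(\tau_v)e^{-\theta_v(\tau_v)}
\prod_{uv\text{ internal}}\psi(\tau_u,\tau_v)
\prod_{uv\in M}e^{-(K/d)\one\{(\tau_u,\tau_v)\text{ is a conflict}\}},
\]
where the sum is over configurations on $W$ in which every set of defects is sparse. This is a function of $\sigma_U$. Use subadditivity of entropy on $U$, and the Gibbs variational principle on $W$ given $\sigma_U$. With Step 3 this gives
\begin{equation}\label{e:split}
\log Z(\Omega)\le\sum_{v\in U}F(m_v)-\frac Kd\sum_{uv\in E,\ u,v\in U}\Prob\big((\sigma_u,\sigma_v)\text{ is a conflict}\big)+\E\log Z_W+o(n).
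\end{equation}

For $a\in\X$, let $g^a_v=\one\{v\in U\}\,(\one\{\sigma_v=a\}-m_v(a))$. Apply both parts of \eqref{e:temper} to $f_v=\one\{v\in U,\ \sigma_v=a\}$. They give
\begin{equation}\label{e:gU}
\E|\A g^a|^2\le4d|U|+o(n),\qquad\text{hence}\qquad
|\E\langle g^a,\A g^b\rangle|\le2\sqrt d\,|U|+o(n).
\end{equation}
So replacing each probability in \eqref{e:split} by $\chi(m_u,m_v)$ changes the right side by at most $CK|U|/\sqrt d+o(n)$.

\smallskip\noindent{\it Step 5. The sum over $W$.}
Fix $\sigma_U$, and fix the defect set $D$ of $\tau_W$ together with its spins. Internal edges between non-defects have weight one. So, without the factors coming from $\theta$ and $M$, the spins at $x\in W\setminus D$ are independent, with laws
\[
\nu_x(a)=z_x^{-1}\lambda_{L_x}(a)\prod_{u\in D:\ ux\text{ internal}}\psi(a,\tau_u).
\]
Both $\nu_x$ and $\lambda_{L_x}$ dominate the measure $z_x\nu_x$. Hence $\|\nu_x-\lambda_{L_x}\|_1\le2(1-z_x)$.

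Discard the factors from $\theta$ and $M$ that involve a defect; each of them is at most one. To the others we apply Finner's inequality \cite{Fin}. It states that $\E\prod_iG_i\le\prod_i\|G_i\|_{p_i}$ for nonnegative functions $G_i$ of independent variables, provided that, for each variable, the sum of $1/p_i$ over the functions depending on it is at most one. Take $p_i=2$ for the vertex factors and $p_i=2d/K^2$ for the edge factors. This is allowed because $M$ has degrees below $d/K^2$. Using $e^{-y}\le1-y/2$ on $[0,1]$, we find that the mean of the retained factors under $\bigotimes_x\nu_x$ is at most
\[
\exp\Big\{-\frac12\sum_{x\in W\setminus D}\langle\theta_x\rangle_{\nu_x}
-\frac K{2d}\sum_{xx'\in M,\ x,x'\notin D}\chi(\nu_x,\nu_{x'})\Big\}.
\]
We compare this with $e^{-P/2}$, where
\[
P=\sum_{v\in W}\langle\theta_v\rangle_{\tilde m_v}+\frac Kd\sum_{uv\in M}\chi(\tilde m_u,\tilde m_v).
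\]
The terms of $P$ involving a given vertex have total coefficient at most $5/K$, and they vanish unless the vertex is in $W_\partial$. So restoring the terms at a defect in $W_\partial$ costs a factor of at most $2$. Replacing $\nu_x$ by $\tilde m_x$ at a non-defect $x\in W_\partial$ costs a factor of at most $e^{5(1-z_x)/K}\le z_x^{-1/2}$. These are exactly the modifications made in \eqref{e:w}. Since every linked component of $D$ is a polymer,
\begin{equation}\label{e:ZW}
Z_W\le e^{-P/2}\,\Xi\prod_{v\in W}\lambda(L_v).
\end{equation}

It remains to remove the truncation in $\theta$. Let $v\in W$ and $a\in L_v$. If $u\in U$ and $uv$ is good, then $\sigma_u$ conflicts with $a$ with probability at most $\eta$. Fewer than $d/K^2$ edges at $v$ are bad. Hence $\E y_v(a)\le K\eta+1/K=2/K$, and so
\[
\theta_v(a)\ge y_v(a)-\tfrac12K\big(y_v(a)-\E y_v(a)\big)^2 .
\]
The difference $y_v(a)-\E y_v(a)$ is $K/d$ times the sum of $(\A g^b)_v$ over the spins $b$ that conflict with $a$. By \eqref{e:gU},
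\begin{equation}\label{e:P}
\E P\ge\frac Kd\sum_{\substack{uv\text{ not internal}\\ \{u,v\}\cap W\ne\varnothing}}\chi(\tilde m_u,\tilde m_v)-\frac{CK^3|U|}d-o(n).
\end{equation}

\smallskip\noindent{\it Step 6. Summing over edges.}
Put $\tilde\zeta_v=\zeta(L_v)$ on $W$ and $\tilde\zeta_v=0$ on $U$, and note that $F(\lambda_L)=\log\lambda(L)$. Combine \eqref{e:split}--\eqref{e:P} with Lemma~\ref{l:poly}, and share each vertex term equally among its $d$ edges. Since $\chi(\tilde m_u,\tilde m_v)=0$ on internal edges and $K^2\le\sqrt d$, we get
\begin{multline*}
\log Z(\Omega)\le\frac1d\sum_{uv\in E}\Big[F(\tilde m_u)+F(\tilde m_v)+\tilde\zeta_u+\tilde\zeta_v-\tfrac12K\chi(\tilde m_u,\tilde m_v)\Big]\\
+\frac{CK|U|}{\sqrt d}+e^{-K/4}|W_\partial|+o(n).
\end{multline*}
On an internal edge the bracket equals $2\Phi_{L_u}$. On any other edge, by Lemma~\ref{l:mf}, it is at most $2\Phi_*+Ce^{-cK}$. On a bad edge, by \eqref{e:bad}, this bound improves by $c\eta^2=cK^{-4}$.

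By \eqref{e:sizes}, the error terms other than $o(n)$ add up to at most
\[
CN\big(K^3d^{-3/2}+K^2e^{-cK}\big).
\]
The gain from the bad edges is $cK^{-4}N/d$. Since $K^7=d^{7/20}$ is much smaller than $\sqrt d$, the gain is at least twice the errors. With \eqref{e:value} we conclude that
\begin{equation}\label{e:final}
\log Z_G\le n\Phi_*-\frac2d\sum_{uv\text{ internal}}(\Phi_*-\Phi_{L_u})-\frac{cN}{K^4d}+\eps n+o(n).
\end{equation}
As $\eps$ was arbitrary, $\limsup_n\phi_n\le\Phi_*$.

Finally, suppose that $\phi_n\to\Phi_*$ along a subsequence, and that $\Phi_L<\Phi_*$ whenever $L=L^*$. By \eqref{e:final} and \eqref{e:sizes}, along this subsequence all but $O(\eps n)$ edges are internal edges $uv$ with $L_u\ne L_u^*$. The implied constant does not depend on $\eps$. Choose one list from each pair $\{L,L^*\}$ with $L\ne L^*$. The vertices that carry a chosen list form one side of a cut containing all these edges.
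\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} A.~Bandyopadhyay and D.~Gamarnik. Counting without sampling: asymptotics of the log-partition function for certain statistical physics models. \emph{Random Structures Algorithms} 33, 2008.

\bibitem{BDS} A.~Basak, A.~Dembo, and A.~Sly. Potts and random cluster measures on locally regular-tree-like graphs. arXiv:2312.16008.

\bibitem{BM} A.~Basak and S.~Mukherjee. Universality of the mean-field for the Potts model. \emph{Probab. Theory Related Fields} 168, 2017.

\bibitem{BBC} F.~Bencs, M.~Borb\'enyi, and P.~Csikv\'ari. Random cluster model on regular graphs. \emph{Comm. Math. Phys.} 399, 2023.

\bibitem{BS} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of finite planar graphs. \emph{Electron. J. Probab.} 6, 2001.

\bibitem{CH} V.~H. Can and R.~van der Hofstad. Random cluster models on random graphs. arXiv:2503.17636.

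\bibitem{DM} A.~Dembo and A.~Montanari. Ising models on locally tree-like graphs. \emph{Ann. Appl. Probab.} 20, 2010.

\bibitem{DMSen} A.~Dembo, A.~Montanari, and S.~Sen. Extremal cuts of sparse random graphs. \emph{Ann. Probab.} 45, 2017.

\bibitem{DMSS} A.~Dembo, A.~Montanari, A.~Sly, and N.~Sun. The replica symmetric solution for Potts models on $d$-regular graphs. \emph{Comm. Math. Phys.} 327, 2014. Numbering refers to the arXiv version of July 2012.

\bibitem{DMS} A.~Dembo, A.~Montanari, and N.~Sun. Factor models on locally tree-like graphs. \emph{Ann. Probab.} 41, 2013.

\bibitem{Fin} H.~Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.} 20, 1992.

\bibitem{GGS} A.~Galanis, L.~A. Goldberg, and J.~Stewart. Fast algorithms for general spin systems on bipartite expanders. \emph{ACM Trans. Comput. Theory} 13, 2021.

\bibitem{GSV} A.~Galanis, D.~\v Stefankovi\v c, and E.~Vigoda. Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region. \emph{J. ACM} 62, 2015.

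\bibitem{GSVY} A.~Galanis, D.~\v Stefankovi\v c, E.~Vigoda, and L.~Yang. Ferromagnetic Potts model: refined \#BIS-hardness and related results. \emph{SIAM J. Comput.} 45, 2016.

\bibitem{GT} D.~Galvin and P.~Tetali. On weighted graph homomorphisms. In \emph{Graphs, Morphisms and Statistical Physics}, Amer. Math. Soc., 2004.

\bibitem{Hay} B.~Hayes. Polish models and sofic entropy. \emph{J. Inst. Math. Jussieu} 17, 2018.

\bibitem{JKR} V.~Jain, F.~Koehler, and A.~Risteski. Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective. In \emph{Proc. STOC}, 2019.

\bibitem{JKP} M.~Jenssen, P.~Keevash, and W.~Perkins. Algorithms for \#BIS-hard problems on expander graphs. \emph{SIAM J. Comput.} 49, 2020.

\bibitem{KLR} F.~Koehler, H.~Lee, and A.~Risteski. Sampling approximately low-rank Ising models: MCMC meets variational methods. In \emph{Proc. COLT}, 2022.

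\bibitem{KP} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103, 1986.

\bibitem{McK} B.~D. McKay. The expected eigenvalue distribution of a large regular graph. \emph{Linear Algebra Appl.} 40, 1981.

\bibitem{Mon} A.~Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19, 2008.

\bibitem{MR} A.~Montanari and M.~Ren. Free energy of Ising models under a spectral condition. arXiv:2608.06500.

\bibitem{SSSZ} A.~Sah, M.~Sawhney, D.~Stoner, and Y.~Zhao. A reverse Sidorenko inequality. \emph{Invent. Math.} 221, 2020.

\bibitem{SS} A.~Sly and N.~Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.} 42, 2014.

\bibitem{Wor} N.~C. Wormald. Models of random regular graphs. In \emph{Surveys in Combinatorics, 1999}, Cambridge Univ. Press, 1999.

\end{thebibliography}

\end{document}
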